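# Furstenberg's intersection conjecture for nonlinear Cantor sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the analogue of Furstenberg's intersection conjecture for continued fractions against any integer base, and for an open and dense set of pairs of smooth Cantor sets. For algebraic self-similar and Fuchsian systems we give an exact formula for the supremum of the dimensions of intersections, with resonances allowed. The main step uses reverse martingale convergence in place of an equidistributed slope or an inverse theorem. By a separate argument we prove the Feng–Huang–Rao embedding conjecture for strongly separated targets on the line, with no Diophantine assumption.

## 1. Introduction

Write $\dim$ for Hausdorff dimension and $\overline{\dim}_B$ for upper box dimension. We study the inequality

$$\overline{\dim}_B\,(A\cap G(B))\le \max\{0,\ \dim A+\dim B-1\},\tag{1.1}$$

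where $G$ is any $C^1$ map with nowhere vanishing derivative.

### Previous results

Furstenberg [Fu] conjectured (1.1), for Hausdorff dimension and affine $G$, when $A$ and $B$ are closed sets invariant under multiplication by multiplicatively independent integers. Shmerkin [Sh] and Wu [Wu] proved this, and Austin [Au] gave a short proof. Corso and Shmerkin [CS] treated several bases.

Shmerkin and Usuki [SU] recently obtained the first such bound for non-homogeneous self-similar sets. They assume a Diophantine condition on the contraction ratios. The weaker embedding conjecture of Feng, Huang and Rao [FHR] was also known only under additional hypotheses, the most general results being those of [AHW, SU].

All these results concern piecewise affine dynamics. To our knowledge, (1.1) was open for Cantor sets that are not smoothly conjugate to affine ones. For example, the intersection of the middle-third Cantor set with a continued fraction Cantor set is null for the natural measures [EFS, HS, SW], but this does not give (1.1).

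### New results

**Theorem A.** *Let $b\ge2$ be an integer. Let $A\subset[0,1]$ be closed and invariant under $x\mapsto bx \bmod 1$. Let $B\subset(0,1)\setminus\mathbb Q$ be compact and invariant under the Gauss map $x\mapsto 1/x\bmod 1$. Then (1.1) holds for every $G$.*

*Moreover, for $s\geq0$, the badly approximable numbers whose orbit closures under these two maps have dimensions summing to at most $1+s$ form a set of dimension at most $s$.*

For instance, the points of the middle-third Cantor set with all partial quotients in $\{1,2\}$ form a set of dimension at most $0.6309\ldots+0.5312\ldots-1<0.163$.

A *system* is a finite family $\Phi=(\varphi_i)$ of $C^\infty$ self-maps of a compact interval, with $0<|\varphi_i'|<1$, that satisfies the open set condition. Its attractor is $K_\Phi$. For a word $u=i_1\cdots i_k$ put $\varphi_u=\varphi_{i_1}\circ\cdots\circ\varphi_{i_k}$. For systems $\Phi$ on $I$ and $\Psi=(\psi_i)$ on $J$, put

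$$D=\dim K_\Phi+\dim K_\Psi,\qquad \Delta=\sup_G\overline{\dim}_B\,(K_\Phi\cap G(K_\Psi)).$$

We will see that $\Delta$ is unchanged if Hausdorff dimension is used.

Write $\mathcal Nf=f''/f'$. For a left-infinite word $\eta=\cdots\eta_2\eta_1$, put $Y_0=\mathrm{id}$, $Y_k=\psi_{\eta_k}\circ\cdots\circ\psi_{\eta_1}$, and

$$\mathcal N_\eta=\lim_k\mathcal NY_k=\sum_{k\ge1}(\mathcal N\psi_{\eta_k}\circ Y_{k-1})\,Y_{k-1}'.\tag{1.2}$$

A *limit geometry with past $\eta$* is a map $g:J\to\mathbb R$ with $\mathcal Ng=\mathcal N_\eta$. This notion is due to Sullivan; see [MY]. Such a $g$ is unique up to affine post-composition, and $g\circ\psi_v$ has past $\eta v$.

**Theorem B.** *We have $\Delta=\max\{0,D-1\}$ in each of the following cases.*

1. *$\Phi$ is any affine system, $\Psi$ is real-analytic, and the functions $\mathcal N_\eta$ of $\Psi$ are pairwise distinct.*
2. *$(\Phi,\Psi)$ belongs to a certain $C^\infty$-open and dense set of pairs. Here each system has a prescribed number (at least two) of maps, whose images are disjoint and lie in the interior of the interval.*

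Suppose both systems consist of Möbius maps. A *common subsystem* is a finite set of pairs $(u,v)$ of nonempty words such that $M\varphi_u=\psi_vM$ for a single Möbius map $M$. Its dimension is that of the attractor of these $\varphi_u$. Let $\rho$ be the supremum of these dimensions, with $\rho=0$ if there is no common subsystem.

**Theorem C.** *Let $\Phi,\Psi$ be systems of Möbius maps with algebraic coefficients. Suppose that both are affine, or that $\Psi$ generates a discrete subgroup of $\mathrm{PGL}_2(\mathbb R)$. Then*

$$\Delta=\max\{0,\ D-1,\ \rho\}.$$

Thus common subsystems are the only obstruction to (1.1) in this class, and they determine exactly how far it fails. Together with the approximation in §5.3, Theorem C contains the Shmerkin–Wu theorem, which we do not use.

**Theorem D.** *Let $A,B\subset\mathbb R$ be self-similar sets with contraction ratios $(r_i)$ and $(s_j)$. Suppose $A$ is not a point and $B$ satisfies the strong separation condition. If $A$ embeds affinely in $B$, then every $|r_i|$ is a product of nonnegative rational powers of the $|s_j|$.*

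This is the Feng–Huang–Rao conjecture for strongly separated targets on the line. We do not prove the sharp bound (1.1) for all non-resonant self-similar sets with transcendental ratios. That question from [SU] remains open.

### Method

Following Furstenberg, we turn a large intersection into a stationary process of magnifications. As in Austin's proof, the changing geometry contributes no entropy. However, the slope need not equidistribute.

The new step is Lemma 3.1. If the measure transverse to the slices has dimension less than one, then the position of a point can be read from the scenery around it. This forces exponentially many magnified slices to agree with super-exponential accuracy, a conclusion modelled on Hochman's theorem [Ho]. Nonlinearity excludes such coincidences, and algebraicity makes them exact.

The convergence of sceneries in §3 is related to the uniform scaling theorem of [BKPW]. The functions (1.2) were used to obtain exponential separation in [BKT]. Section 7 adapts the summation over disjoint ranges of scales from the proofs of the exact overlaps conjecture [OA, KK].

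## 2. A stationary process

We use the following standard facts about systems; see [PU].

**(F1)** Uniformly in $u$, we have $\max|\varphi_u'|\lesssim\min|\varphi_u'|$ and $\|\varphi_u^{(j)}\|_\infty\lesssim_j\|\varphi_u'\|_\infty$ for $j\geq1$. In particular, (1.2) converges geometrically in every $C^r$ norm.

**(F2)** Fix $C\geq1$. There are $O(r^{-\dim K_\Phi})$ words with $r/C\le\|\varphi_u'\|_\infty\le Cr$. For only $O(1)$ of them does $\varphi_u(I)$ meet a given interval of length $Cr$. Distinct words define distinct maps.

Fix $\Phi,\Psi,G$ and put

$$\beta=\max\{\overline{\dim}_B(K_\Phi\cap G(K_\Psi)),\ D-1\}.$$

Fix a large integer $\lambda$. All logarithms and entropies are in base $\lambda$. For a pair of words $w=(u,v)$ write $F_w=\varphi_u\times\psi_v$. Pairs are concatenated coordinatewise.

A word $u$ has *level $n$* if $\|\varphi_u'\|_\infty\le\lambda^{-n}$ and no proper prefix has this property. A pair has level $n$ if both its words do. Put $P^t(x,y)=x-G(y)-t$. Let $M_n$ be the maximum over $t$ of the number of level-$n$ pairs $w$ for which $P^t\circ F_w$ has a zero. Then

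$$\limsup_n\tfrac1n\log M_n\ge\beta.\tag{2.1}$$

Taking $t=0$ gives the first term of $\beta$. For the second, there are at least $\lambda^{(D-o(1))n}$ level-$n$ pairs. Each is counted for an interval of $t$ of length $\gtrsim\lambda^{-n}$, and all these intervals lie in a bounded set.

Let $\mathcal S$ be the closure in $C^1(I\times J)$ of the set of those functions $\lambda^nP^t\circ F_w$, with $w$ of level $n$, that have a zero. It is compact by (F1) and Arzelà–Ascoli. Its elements have the form $f(x)-g(y)$ with $L^{-1}\le|f'|,|g'|\le L$, where $L$ does not depend on $\lambda$. Define

$$\mathcal W_n=\{(u,v):\ L^{-2}\le\lambda^n|\varphi_u'|\le L^2,\ \ L^{-2}\le\lambda^n|\psi_v'|\le L^2\},$$

$$\Omega=\{(P_n,a_n)_{n\in\mathbb Z}\in(\mathcal S\times\mathcal W_1)^{\mathbb Z}:\ P_{n+1}=\lambda P_n\circ F_{a_n}\text{ for all }n\}.$$

Let $T$ be the shift on the compact space $\Omega$. By (F2), $\#\mathcal W_n=O(\lambda^{Dn})$.

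Write $a_{[0,n)}$ for the string $(a_0,\dots,a_{n-1})$, and $w_n=(u_n,v_n)$ for its concatenation. Since $P_n=\lambda^nP_0\circ F_{w_n}$, we have $w_n\in\mathcal W_n$. A given pair has at most $C_0$ prefix pairs in any $\mathcal W_k$, where $C_0$ does not depend on $\lambda$. Put $\varepsilon_0=\log C_0$. Then

$$\text{each value of }w_n\text{ comes from at most }\lambda^{\varepsilon_0n}\text{ strings }a_{[0,n)},\tag{2.2}$$

and $\varepsilon_0\to0$ as $\lambda\to\infty$.

Let $z_n=(x_n,y_n)\in K_\Phi\times K_\Psi$ be the point coded by $a_na_{n+1}\cdots$. Since $\mathcal S$ is bounded, $P_n(z_n)=0$.

If $P_0=f(x)-g(y)$, then $f$ and $g$ are limit geometries, with pasts given by $\cdots a_{-2}a_{-1}$. Indeed, $g'=\lambda^m(g_{-m}'\circ\psi_v)\psi_v'$, where $P_{-m}=f_{-m}-g_{-m}$ and $v$ is the second word of $a_{-m}\cdots a_{-1}$. The functions $g_{-m}'$ are equicontinuous and bounded away from zero. Hence $g'(y)/g'(\tilde y)=\lim_m\psi_v'(y)/\psi_v'(\tilde y)$, as required. In particular, the $P_n$ are uniformly bounded in every $C^r$ norm.

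Fix $o\in I\times J$, and put $X_n=-P_n(o)$ and $p_n=P_n+X_n$. The variable $X_n$ is bounded, and it specifies which level curve of $p_n$ passes through $z_n$. We have

$$p_{n+1}=\lambda\big(p_n\circ F_{a_n}-p_n(F_{a_n}o)\big),\qquad X_n=p_n(F_{a_n}o)+\lambda^{-1}X_{n+1}.\tag{2.3}$$

Define

$$\mathcal F_n=\sigma\big((p_k)_{k\le n},(a_k)_{k<n}\big),\qquad \mathcal G_n=\sigma\big((P_k)_{k\le n},(a_k)_{k<n}\big)=\mathcal F_n\vee\sigma(X_n).$$

Both filtrations pass from time $n$ to time $n+1$ by adjoining $a_n$. The *past* of $\omega\in\Omega$ means the data generating $\mathcal F_0$. For an invariant probability measure $\mathbb P$, put

$$h=H(a_0\mid\mathcal F_0),\qquad \gamma=H(a_0\mid\mathcal G_0).$$

**Lemma 2.1.** *There is an ergodic $\mathbb P$ on $\Omega$ with $\gamma\ge\beta$.*

*Proof.* Choose uniformly one of the $M_n$ pairs counted for a maximizing $t$. Its ancestors define a random trajectory $(P_k,a_k)_{0\le k<n}$ with $P_0=P^t$, and

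$$\sum_{k<n}H(a_k\mid a_{[0,k)})=\log M_n.$$

Fill all other coordinates with a fixed element of $\mathcal S\times\mathcal W_1$, and average the first $n$ shifts of the resulting law. Every weak limit of these averages is invariant and supported on $\Omega$.

The quantity $H(a_0\mid\mathcal G_0)$ is the infimum of $\int-\log q_{a_0}$ over positive probability vectors $q$ that depend continuously on the coordinates generating $\mathcal G_0$. It is therefore concave and upper semicontinuous in the measure. By (2.1), some limit has $\gamma\ge\beta$.

Invariant sets belong to $\mathcal G_0$ modulo null sets, so $\gamma$ is the average of its values on ergodic components. Choose a component with $\gamma\geq\beta$. ∎

Fix this $\mathbb P$. By the chain rule and the ergodic theorem, the conditional probabilities of the observed string satisfy, almost surely,

$$\mathbb P(a_{[0,n)}\mid\mathcal F_0)=\lambda^{-hn+o(n)},\qquad \mathbb P(a_{[0,n)}\mid\mathcal G_0)=\lambda^{-\gamma n+o(n)}.\tag{2.4}$$

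**Lemma 2.2.** *The Kolmogorov–Sinai entropy of $T$ equals $h$, and $h\le D+\varepsilon_0$.*

*Proof.* The inequality follows from $nh=H(a_{[0,n)}\mid\mathcal F_0)$ and (2.2).

Let $b_k$ be the cell containing $p_k$ in a finite partition with null boundaries. The entropy of the process $(a_k,b_k)$ is

$$H(b_0\mid a_{<0},b_{<0})+H(a_0\mid a_{<0},b_{\le0}).\tag{2.5}$$

We claim that the first term vanishes. Let $e$ be the cell of $p_0$ in a finite partition of diameter $\delta$. By (2.3) and the definition of $\mathcal W_k$, the data $(e,a_{[0,k)})$ determine $p_k$ to within $O(\delta)$, uniformly in $k$. Given $\varepsilon>0$, for small $\delta$ Fano's inequality therefore gives $H(b_k\mid e,a_{[0,k)})\le\varepsilon$ for all $k\geq 0$. By the chain rule,

$$nH(b_0\mid a_{<0},b_{<0})\le\sum_{k<n}H(b_k\mid a_{[0,k)},b_{[0,k)})\le H(e)+n\varepsilon.$$

This proves the claim.

Now refine the partition, with diameters tending to zero. The second term of (2.5) tends to $h$. The sum tends to the entropy of $T$, because $(p_k,a_k)_{k\in\mathbb Z}$ determines every $X_k$ by (2.3). ∎

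**Lemma 2.3.** *Almost surely, the conditional law of $x_0$ given $\mathcal G_0$ vanishes on sets of dimension less than $\gamma-\varepsilon_0$.*

*Proof.* Given $P_0$, confining $x_0$ to an interval of length $\lambda^{-n}$ confines $y_0$ to one of length $O(\lambda^{-n})$. By (F2) and (2.2), this leaves $O(\lambda^{\varepsilon_0n})$ strings $a_{[0,n)}$. Restrict to a set on which the second estimate in (2.4) is uniform, and apply the mass distribution principle. ∎

Suppose $\gamma>\varepsilon_0$. By Lemma 2.3 and stationarity, the zero set of $P_n$ is almost surely the graph of a smooth function $\kappa_n$ on a nondegenerate interval $I_n$. The derivatives of $\kappa_n$ of each order are uniformly bounded, and $|\kappa_n'|\geq L^{-2}$. The lemma also gives

$$\dim\big(K_\Phi\cap\kappa_0^{-1}(K_\Psi)\big)\ge\beta-\varepsilon_0.$$

Extend $\kappa_0^{-1}$ to $J$ and let $\lambda\to\infty$. This shows that $\Delta$ can be computed with Hausdorff dimension, and that always

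$$\Delta\ge\max\{0,D-1\}.\tag{2.6}$$

## 3. Reading a position from its scenery

Let $\mu_\omega$ be the conditional law of $X_0$ given $\mathcal F_0$, chosen as a Borel function of the past of $\omega$.

**Lemma 3.1 (markers).** *Suppose $h-\gamma<1$, and let $\varepsilon>0$. There are $\delta\in(0,1)$, an integer $k_0$, and a finite-valued measurable function $m$ on $\Omega$ with $\mathbb P(m=0)<\varepsilon$, such that the following holds. If $\omega,\omega'$ have the same past, $k\ge k_0$, and $m(T^k\omega)=m(T^k\omega')\ne0$, then*

$$|X_0(\omega)-X_0(\omega')|\notin[\delta\lambda^{-k-1},\delta\lambda^{-k}].$$

*Proof.* Let $\mathcal D$ be the set of half-open $\lambda$-adic subintervals of $[0,1)$. Give it a probability measure with positive weights. For a measure $\mu$ on $\mathbb R$, define an element of $\mathcal B=L^1([0,1)\times\mathcal D)$ by

$$V(\mu,x,k)(s,Q)=\frac{\mu\big(x+\lambda^{-k}(Q-s)\big)}{\mu\big(x+\lambda^{-k}([0,1)-s)\big)},$$

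with $0/0=0$. For $0\le t\le s<1$ we have

$$V(\mu,x+t\lambda^{-k},k)(s,Q)=V(\mu,x,k)(s-t,Q).\tag{3.1}$$

Put $V_k(\omega)=V(\mu_{T^{-k}\omega},X_{-k}(\omega),k)$, so that

$$V_k(T^k\omega)=V(\mu_\omega,X_0(\omega),k).\tag{3.2}$$

*Step 1: $V_k$ converges almost surely in $\mathcal B$.* Let $s$ be uniform on $[0,1)$ and independent of $\omega$. Put

$$\mathcal H_k=\mathcal F_{-k}\vee\sigma(\lambda^kX_{-k}-s).$$

By (2.3), $\lambda^{k+1}X_{-k-1}-\lambda^kX_{-k}$ is $\mathcal F_{-k}$-measurable. Hence $\mathcal H_{k+1}\subset\mathcal H_k$.

Given $\mathcal F_{-k}$, conditioning further on $Y=\lambda^kX_{-k}-s$ restricts the law of $\lambda^kX_{-k}$ to $[Y,Y+1)$. Therefore

$$V_k(\omega)(s,Q)=\mathbb P(s\in Q\mid\mathcal H_k).$$

By the reverse martingale theorem this converges almost surely to $V_\infty(\omega)(s,Q)=\mathbb P(s\in Q\mid\mathcal H_\infty)$, where $\mathcal H_\infty=\bigcap_k\mathcal H_k$. Fubini's theorem and bounded convergence give convergence in $\mathcal B$.

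*Step 2: the limit has dimension less than one.* Let $Q_n(s)\in\mathcal D$ be the interval of length $\lambda^{-n}$ containing $s$, and let $Ss=\lambda s\bmod1$. For $k\le\infty$ put

$$q_k(\omega,s)=V_k(\omega)(s,Q_1(s)),\qquad \alpha_k=\mathbb E(-\log q_k)=H(Q_1(s)\mid\mathcal H_k).$$

Then $\alpha_k\to\alpha_\infty$. Since $Q_n(s)-s=\lambda^{-n}([0,1)-S^ns)$, telescoping gives

$$V_k(\omega)(s,Q_n(s))=\prod_{i<n}q_{k+i}(T^i\omega,S^is).\tag{3.3}$$

Let $k\to\infty$. The product $T\times S$ is ergodic because $S$ is mixing. Hence, almost surely,

$$V_\infty(\omega)(s,Q_n(s))=\lambda^{-\alpha_\infty n+o(n)}.\tag{3.4}$$

Taking instead $k=0$ in (3.3), we obtain

$$\sum_{i<n}\alpha_i\le\mathbb E\big[-\log\mu_\omega\big(X_0+\lambda^{-n}([0,1)-s)\big)\big].$$

The right side is the average of $H(Z\mid\mathcal F_0)$ over translates of the grid of mesh $\lambda^{-n}$, where $Z$ is the cell containing $X_0$. The past and $a_{[0,n)}$ determine $X_0$ to within $O(\lambda^{-n})$. So for every such grid,

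$$nh+O(1)\ge H(Z,a_{[0,n)}\mid\mathcal F_0)\ge H(Z\mid\mathcal F_0)+H(a_{[0,n)}\mid\mathcal G_0)=H(Z\mid\mathcal F_0)+n\gamma.$$

Thus $\alpha_\infty\le h-\gamma<1$.

*Step 3: the limit has no small periods.* Almost surely, $V_\infty(\omega)$ is not essentially constant in $s$. To see this, suppose that $V_\infty(\omega)(s,Q)=\zeta(Q)$ for almost every $s$ and all $Q$. The values of $\zeta$ on each level sum to at most one. Choose $\alpha_\infty<\alpha<1$. The level-$n$ intervals with $\zeta(Q)\ge\lambda^{-\alpha n}$ have total length at most $\lambda^{(\alpha-1)n}\to0$. This contradicts (3.4).

For $W\in\mathcal B$ and $0<t<1$, let $d_t(W)$ be the $L^1$ norm of $W(s,Q)-W(s-t,Q)$ on $[t,1)\times\mathcal D$. It is continuous in $t$ and $2$-Lipschitz in $W$. An integrable function with arbitrarily small periods is essentially constant. So, almost surely, $d_t(V_\infty(\omega))>0$ for all sufficiently small $t>0$.

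*Step 4: the markers.* Choose $\delta$, then $\theta>0$, then $k_0$ and finitely many disjoint Borel subsets of the separable space $\mathcal B$, each of diameter at most $\theta$. We can arrange that, with probability greater than $1-\varepsilon$:

- $d_t(V_\infty(\omega))>6\theta$ for all $t\in[\delta/\lambda,\delta]$;
- $\|V_k(\omega)-V_\infty(\omega)\|\le\theta$ for all $k\ge k_0$;
- $V_\infty(\omega)$ belongs to one of the chosen sets.

On this event let $m(\omega)\geq1$ be the index of that set. Elsewhere put $m=0$.

Let $\omega,\omega',k$ be as in the statement, and put $W=V_k(T^k\omega)$ and $W'=V_k(T^k\omega')$. Then $\|W-W'\|\le3\theta$. If the conclusion fails, we may assume by symmetry that $X_0(\omega')=X_0(\omega)+t\lambda^{-k}$ with $t\in[\delta/\lambda,\delta]$. Since $\mu_\omega=\mu_{\omega'}$, equations (3.1) and (3.2) give $d_t(W)\le3\theta$. But $d_t(W)>6\theta-2\theta$, a contradiction. ∎

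## 4. Large intersections force coincidences

Define

$$R_{n,C}(\omega)=\{w\in\mathcal W_n:\ |P_0(F_wz_n)|\le\lambda^{-Cn}\}.$$

These are the pairs that can replace $w_n$ while keeping the point extremely close to the curve $P_0=0$.

**Proposition 4.1.** *If $h-\gamma<1$, then almost surely, for every $C$,*

$$\liminf_n\tfrac1n\log\#R_{n,C}\ge\gamma-\varepsilon_0.$$

*Proof.* Fix an integer $C\ge1$ and a number $\sigma<\gamma-\varepsilon_0$. Put $N=(C+1)n$. Take a small $\varepsilon>0$ and apply Lemma 3.1. Almost surely, the following hold for all large $n$.

**(a)** $\mathbb P(a_{[0,N)}\mid\mathcal F_0)\le\lambda^{-(h-\varepsilon)N}$.

**(b)** The string $(a_k,m\circ T^k)_{n\le k<N}$ belongs to a fixed set of at most $\lambda^{(h+\varepsilon)(N-n)}$ strings, and at most $\varepsilon N$ of its markers are zero.

**(c)** $X_0$ belongs to a union of $O(\lambda^{(h-\gamma+3\varepsilon)n})$ intervals of length $\lambda^{-n}$, which depend only on $n$ and the past.

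Property (a) is (2.4). For (b), Lemma 2.2 shows that the process $(a_k,m\circ T^k)$ has a finite-order Markov approximation of entropy less than $h+\varepsilon$. By the ergodic theorem at times $n$ and $N$, the observed string eventually has Markov probability at least $\lambda^{-(h+\varepsilon)(N-n)}$. This gives the first assertion. The ergodic theorem also gives the second.

For (c), fix the past and write $\mu=\mu_\omega$. At most $\lambda^{(h+\varepsilon)n}$ strings of length $n$ have conditional probability at least $\lambda^{-(h+\varepsilon)n}$. Each confines $X_0$ to an interval of length $O(\lambda^{-n})$. Call such a string *light* if its interval has $\mu$-mass at most $\lambda^{-(h-\gamma+3\varepsilon)n}$.

Consider the event that $a_{[0,n)}$ is light and $\mathbb P(a_{[0,n)}\mid\mathcal G_0)\le\lambda^{-(\gamma-\varepsilon)n}$. Integrating over $X_0$ bounds its conditional probability by

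$$\lambda^{(h+\varepsilon)n}\lambda^{-(h-\gamma+3\varepsilon)n}\lambda^{-(\gamma-\varepsilon)n}=\lambda^{-\varepsilon n}.$$

By (2.4) and Borel–Cantelli, $X_0$ eventually lies in the interval of one of the remaining strings. These intervals have mass greater than $\lambda^{-(h-\gamma+3\varepsilon)n}$, so a maximal disjoint subfamily yields (c).

Keep the past fixed. Let $E_n$ be the set of $\omega$ with this past that satisfy (a)–(c) and $\#R_{n,C}(\omega)\le\lambda^{\sigma n}$. Partition $E_n$ according to the string in (b) and an interval of length $\delta\lambda^{-n}$ containing $X_0$.

Refine this partition successively for $k=n,\dots,N-1$. Suppose the values of $X_0$ in a class have diameter at most $\delta\lambda^{-k}$. If the marker at $k$ is nonzero, Lemma 3.1 shows that they already have diameter at most $\delta\lambda^{-k-1}$. If it is zero, split the class into $\lambda$ parts to achieve this. We end with

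$$O\big(\lambda^{(h+\varepsilon)(N-n)+(h-\gamma+3\varepsilon)n+\varepsilon N}\big)$$

classes, on each of which $X_0$ varies by at most $\lambda^{-N}$.

Let $\omega,\omega'$ lie in one class. Their functions $P_0$ differ by at most $\lambda^{-N}$, and their points $z_n$ differ by $O(\lambda^{n-N})$. Since $P_0(F_{w_n}z_n)=0$ for $\omega'$, it follows that $w_n(\omega')\in R_{n,C}(\omega)$ when $n$ is large. By (2.2), each class therefore contains at most $\lambda^{(\sigma+\varepsilon_0)n}$ strings $a_{[0,N)}$.

By (a), the conditional probability of $E_n$ is

$$O\big(\lambda^{(\sigma+\varepsilon_0-\gamma)n+6\varepsilon N}\big).$$

This is summable if $\varepsilon$ is small, and Borel–Cantelli completes the proof. ∎

We next upgrade closeness at a point to high-order contact of curves. Assume $\gamma>\varepsilon_0$ and write $P_0=f(x)-g(y)$. For $w=(u,v)\in\mathcal W_n$ put

$$f_w=\lambda^nf\circ\varphi_u,\qquad g_w=\lambda^ng\circ\psi_v,\qquad E_w=f_w-g_w\circ\kappa_n\quad\text{on }I_n.$$

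Thus $E_{w_n}=0$. The derivatives of these functions of each positive order are uniformly bounded.

Call a quantity *negligible* if it is $o(\lambda^{-Cn})$ for every $C$, uniformly over the pairs $w$ under consideration.

**Theorem 4.2.** *Suppose $\beta>\max\{0,D-1\}$ and $\lambda$ is sufficiently large. Then $\gamma>\varepsilon_0$, and almost surely there are sets $R_n\subset\mathcal W_n$ such that*

$$\liminf_n\tfrac1n\log\#R_n\ge\gamma-\varepsilon_0$$

*and, for each $j\ge0$, the numbers $E_w^{(j)}(x_n)$, $w\in R_n$, are negligible.*

*Proof.* For large $\lambda$, Lemmas 2.1 and 2.2 give $\gamma>\varepsilon_0$ and $h-\gamma\le D+\varepsilon_0-\beta<1$.

We claim that for all $j\geq0$ and $C\geq1$ there is $C'>C$ such that, almost surely, for all large $n$ and all $w\in\mathcal W_n$,

$$|E_w^{(j)}(x_n)|\le\lambda^{-C'n}\quad\Longrightarrow\quad|E_w^{(j+1)}(x_n)|\le\lambda^{-Cn}.\tag{4.1}$$

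Condition on $\mathcal G_0$. The function $E_w$ is then determined by $(w_n,w)$, for which there are $O(\lambda^{2Dn})$ possibilities. For each, divide $I_n$ into $O(\lambda^{Cn})$ intervals on which $E_w^{(j+1)}$ varies by at most $\frac12\lambda^{-Cn}$.

Suppose one of these intervals contains a point where $|E_w^{(j+1)}|>\lambda^{-Cn}$. Then $E_w^{(j)}$ is monotone on it, and the part where $|E_w^{(j)}|\le\lambda^{-C'n}$ is an interval of length at most $4\lambda^{-(C'-C)n}$.

So failure of (4.1) puts $x_0=\varphi_{u_n}(x_n)$ in a fixed union of $O(\lambda^{(C+2D)n})$ intervals of that length. The points lying in infinitely many of these unions form a set of dimension at most $(C+2D)/(C'-C)$. For large $C'$, Lemma 2.3 proves the claim.

Finally, $E_w(x_n)=\lambda^nP_0(F_wz_n)$. Given $r$ and $C$, apply (4.1) $r$ times. We find $C''$ such that, for large $n$, every $w\in R_{n,C''}$ satisfies $|E_w^{(j)}(x_n)|\le\lambda^{-Cn}$ for $0\le j\le r$. Use Proposition 4.1, and let $r$ and $C$ tend to infinity sufficiently slowly with $n$. ∎

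Since $E_w(x_n)$ is bounded, (F2) shows that each $v$ occurs in only $O(1)$ pairs $(u,v)\in R_n$. Thus *$R_n$ contains exponentially many distinct second words.*

## 5. Proofs of Theorems A and B

### 5.1. A criterion

Let $\eta,\tilde\eta$ be pasts for $\Psi$, and let $y\in J$. Take the corresponding limit geometries $g,\tilde g$ with value $0$ and derivative $1$ at $y$. Put $\tau=\tilde g\circ g^{-1}$ and

$$\mathbf j_r(\eta,\tilde\eta,y)=(\tau''(0),\dots,\tau^{(r)}(0))\in\mathbb R^{r-1}.$$

Let $s\in\mathbb R$ act on $\mathbb R^{r-1}$ by $s*(c_2,\dots,c_r)=(sc_2,\dots,s^{r-1}c_r)$. Directly from the definition,

$$\mathbf j_r(\eta v,\tilde\eta v,y)=\psi_v'(y)*\mathbf j_r(\eta,\tilde\eta,\psi_v(y)).\tag{5.1}$$

Let $\mathcal J_r(\Psi)$ be the compact set of values of $\mathbf j_r$ on

$$\Xi=\{(\eta,\tilde\eta,y):\eta_1\ne\tilde\eta_1,\ y\in J\}.$$

Let $\mathcal C_r(\Phi)$ be the closure of $\{0\}\cup(\mathbb R*\mathcal J_r(\Phi))$. It is invariant under the action of $\mathbb R$. By (5.1), it contains every value of $\mathbf j_r$ for $\Phi$.

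**Proposition 5.1.** *If $\mathcal J_r(\Psi)\cap\mathcal C_r(\Phi)=\varnothing$ for some $r$, then $\Delta=\max\{0,D-1\}$.*

*Proof.* Otherwise, by (2.6), Theorem 4.2 applies for some $G$. Let $\eta$ be the past of $g$. For $w=(u,v)\in R_n$, on the interval $f_{w_n}(I_n)$ we have

$$f_w\circ f_{w_n}^{-1}=g_w\circ g_{w_n}^{-1}+E_w\circ f_{w_n}^{-1}.$$

The first $r$ derivatives of the last term at $\xi=f_{w_n}(x_n)$ are negligible. The other two terms have bounded derivatives, and their first derivatives are bounded away from zero.

Consider the vector $(\Theta^{(j)}(\xi)/\Theta'(\xi))_{2\le j\le r}$. For $\Theta=f_w\circ f_{w_n}^{-1}$, it belongs to $\mathcal C_r(\Phi)$. For $\Theta=g_w\circ g_{w_n}^{-1}$, it equals

$$g_{w_n}'(y_n)^{-1}*\mathbf j_r(\eta v_n,\eta v,y_n).$$

Hence $\mathbf j_r(\eta v_n,\eta v,y_n)$ is at negligible distance from $\mathcal C_r(\Phi)$.

The maps $\psi_v$ and $\psi_{v_n}$ have comparable derivatives. So for only $O(1)$ words $v$ is one of $v,v_n$ a suffix of the other. Choose $w\in R_n$ for which this does not happen, and remove the longest common suffix of $v$ and $v_n$. By (5.1),

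$$\mathbf j_r(\eta v_n,\eta v,y_n)=s*c,\qquad c\in\mathcal J_r(\Psi),\qquad L^{-2}\lambda^{-n}\le|s|\le1.$$

Acting by $s^{-1}$ shows that $c$ is at negligible distance from $\mathcal C_r(\Phi)$. This is impossible, since a compact set has positive distance from a disjoint closed set. ∎

### 5.2. Proof of Theorem B(1)

The identity $\tilde g=\tau\circ g$ gives

$$(\mathcal N\tau\circ g)\,g'=\mathcal N_{\tilde\eta}-\mathcal N_\eta.\tag{5.2}$$

Since $\Phi$ is affine, $\mathcal C_r(\Phi)=\{0\}$. Suppose $0\in\mathcal J_r(\Psi)$ for every $r$. By compactness, all the $\mathbf j_r$ vanish at a single point $(\eta,\tilde\eta,y)\in\Xi$. By (5.2), $\mathcal N_{\tilde\eta}-\mathcal N_\eta$ vanishes to infinite order at $y$.

This function is analytic, because (1.2) converges uniformly on a complex neighbourhood of $J$. So it is identically zero, contrary to the hypothesis. Proposition 5.1 therefore applies. ∎

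### 5.3. Proof of Theorem A

Code $A\cup\{0,1\}$ by a base-$b$ subshift, and code $B$ by partial quotients. The second alphabet is finite because $B$ is compact, invariant, and does not contain $0$.

For $k\ge2$, let $\Phi_k,\Psi_k$ be the systems of inverse branches given by the words of length $k$ in these subshifts. Their attractors contain $A$ and $B$.

The dimensions of these attractors tend to $\dim A$ and $\dim B$. We recall the standard argument for $B$. The ratio of entropy to Lyapunov exponent of an ergodic measure on $B$ is its dimension, and so is at most $\dim B$. For $s>\dim B$, the variational principle therefore gives $\sum_{\psi\in\Psi_k}\|\psi'\|_\infty^s<1$ for large $k$. Hence $\dim K_{\Psi_k}\le s$.

For a word $v=v_1\cdots v_m$ of partial quotients, with convergent denominators $q_i$, we have

$$\mathcal N\psi_v(y)=-\frac2{y+q_m/q_{m-1}},\qquad \frac{q_m}{q_{m-1}}=[v_m;v_{m-1},\dots,v_1].$$

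Writing a past of $\Psi_k$ as a sequence $\cdots\eta_2\eta_1$ of partial quotients, we get

$$\mathcal N_\eta(y)=-\frac{2}{y+[\eta_1;\eta_2,\dots]}.$$

These functions are pairwise distinct. Theorem B(1) applies, and letting $k\to\infty$ proves (1.1).

For the last assertion, fix $\varepsilon>0$ and apply this approximation to the two orbit closures of a number in question. The number lies in $K_\Phi\cap K_\Psi$ for one of countably many such pairs with $D<1+s+\varepsilon$. Each of these intersections has dimension at most $s+\varepsilon$. ∎

### 5.4. Proof of Theorem B(2)

Choose $\nu_0,\nu$ with $0<\nu_0<|\psi_i'|<\nu<1$. Give two pasts distance $\nu^k$ if their longest common suffix has length $k$. Then $\Xi$ has finite box dimension $d_\Psi$.

By (5.2),

$$\tau^{(j+2)}(0)=(\mathcal N_{\tilde\eta}-\mathcal N_\eta)^{(j)}(y)+\Pi_j,\tag{5.3}$$

where $\Pi_j$ is a universal polynomial in the derivatives of $\mathcal N_\eta,\mathcal N_{\tilde\eta}$ at $y$ of order less than $j$. By (F1), $\mathbf j_r$ is Lipschitz on $\Xi$. Hence $\overline{\dim}_B\mathcal J_r(\Psi)\le d_\Psi$ *for every $r$*.

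In a smooth finite-dimensional family of nearby systems, each mixed derivative of the $k$th term of (1.2) is $O(k^{O(1)}\nu^k)$. So $\mathbf j_r$ depends smoothly on the parameters, and its parameter derivatives are continuous on $\Xi$.

**Lemma 5.2.** *Given $\Psi$ and $d$, the following holds for all large $r$. If $Z\subset\mathbb R^{r-1}$ is a countable union of sets of upper box dimension at most $d$, then there are systems $\tilde\Psi$ arbitrarily close to $\Psi$ with $\mathcal J_r(\tilde\Psi)\cap Z=\varnothing$.*

*Proof.* Choose $j_0$ with $2\nu_0^{-1}\sum_{k\ge1}\nu^{k(j_0+1)}<\frac12$. Let $\pi$ be the projection onto the coordinates $\tau^{(j+2)}(0)$, $j_0\le j\le r-2$. Their number is $q=r-1-j_0$. Take $r$ so large that $q>d+d_\Psi$.

We claim that, at each point of $\Xi$, the first variations of $\pi\mathbf j_r$ under perturbations of $\Psi$ span $\mathbb R^q$.

Perturb $\psi_i$ in the direction of a smooth function $\chi$. By (1.2), the first variation of $\mathcal N_\eta^{(j)}(y)$ is

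$$\sum_{k:\,\eta_k=i}\frac{\chi^{(j+2)}(Y_{k-1}(y))}{\psi_i'(Y_{k-1}(y))}\,Y_{k-1}'(y)^{j+1}+O(\|\chi\|_{C^{j+1}}).$$

Take $i=\tilde\eta_1$, and let $\chi$ be the sinusoid with $\chi^{(j+2)}(x)=\cos M(x-y)$. Then $\|\chi\|_{C^{j+1}}=O(1/M)$. The term $k=1$ has modulus at least one, and it occurs for $\tilde\eta$ but not for $\eta$.

By (5.3), for $j\ge j_0$ the variation of $\tau^{(j+2)}(0)$ has modulus at least $\frac12-O(1/M)$. The variations of all lower coordinates are $O(1/M)$. So no nonzero linear form on $\mathbb R^q$ annihilates all variations: take $j$ to be its highest nonzero coordinate and let $M\to\infty$. This proves the claim.

By compactness of $\Xi$, finitely many directions suffice at all points simultaneously. They define a family $\Psi^\theta$ such that the maps $\theta\mapsto\pi\mathbf j_r^\theta(\xi)$ are submersions on a small ball about $0$, uniformly in $\xi\in\Xi$. In this ball, the preimage of any $\varepsilon$-ball under such a map has volume $O(\varepsilon^q)$.

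Let $Z'$ be one of the given pieces of $Z$. Taking $\varepsilon$-nets in $\Xi$ and $\pi Z'$, we see that the parameters for which $\mathcal J_r(\Psi^\theta)$ meets $Z'$ have volume at most $\varepsilon^{q-d-d_\Psi-o(1)}$. This tends to zero. So almost every small $\theta$ works. ∎

Let $\mathcal U$ be the set of pairs such that, for some $r$,

$$0\notin\mathcal J_r(\Phi)\qquad\text{and}\qquad\mathcal J_r(\Psi)\cap\mathcal C_r(\Phi)=\varnothing.$$

Under the first condition, $|s*c|\to\infty$ as $|s|\to\infty$, uniformly for $c$ near $\mathcal J_r(\Phi)$. So $\mathcal C_r(\Phi)=\mathbb R*\mathcal J_r(\Phi)$, and only bounded $s$ matter in the second condition. Since $\mathbf j_r$ depends continuously on the system, $\mathcal U$ is open.

For density, first apply Lemma 5.2 to $\Phi$ with $Z=\{0\}$. The resulting system $\tilde\Phi$ has $0\notin\mathcal J_r(\tilde\Phi)$ for one $r$, and hence for all larger $r$. For these $r$, the set $\mathcal C_r(\tilde\Phi)$ is a countable union of sets of upper box dimension at most $d_{\tilde\Phi}+1$. Now apply the lemma to $\Psi$, with $r$ large and $Z=\mathcal C_r(\tilde\Phi)$.

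Proposition 5.1 applies throughout $\mathcal U$. ∎

## 6. Proof of Theorem C

If $K'$ is the attractor of a common subsystem, then $M(K')\subset K_\Psi$, because $M$ carries attracting fixed points to attracting fixed points. Restricting to a small cylinder of $K'$ avoids the pole of $M$ and shows that $\Delta\ge\rho$.

By (2.6), it remains to prove $\rho\ge\beta$ whenever $\beta>\max\{0,D-1\}$. We apply Theorem 4.2 and show that $\rho\ge\gamma-\varepsilon_0$. Letting $\lambda\to\infty$ then finishes the proof.

In a common subsystem contained in $\mathcal W_n$, distinct pairs have distinct first words. By (F2), a fixed positive proportion of the intervals $\varphi_u(I)$ are pairwise disjoint. Hence

$$\text{a common subsystem of }\lambda^{\sigma n}\text{ pairs in }\mathcal W_n\text{ has dimension at least }\sigma-O(1/n).\tag{6.1}$$

Represent Möbius maps by matrices of determinant $\pm1$. The entries of the generators lie in a real number field $\mathbb K$. Entries of products of $O(n)$ generators and their inverses have logarithmic height $O(n)$. By Liouville's inequality, a nonzero element of $\mathbb K$ of height $O(n)$ has modulus between $e^{-O(n)}$ and $e^{O(n)}$.

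**Lemma 6.1.** *Let $0\ne\xi\in\mathbb R^d$. For each $n$, take a family of linear forms whose coefficients lie in $\mathbb K$ and have height $O(n)$. Suppose their values at $\xi$ are negligible, and let $Z_n$ be their common kernel. Then $\operatorname{dist}(\xi,Z_n)\to0$. If also $\dim Z_n\le1$ for all large $n$, then $Z_n=\mathbb R\xi$ for all large $n$.*

*Proof.* For the first assertion, apply Cramer's rule and Liouville's inequality to a maximal independent subfamily. Applying that assertion to the union of the $n$th and $(n+1)$st families shows that $Z_n\cap Z_{n+1}\ne\{0\}$ for large $n$. Under the extra hypothesis, $Z_n$ is therefore eventually a fixed line, and this line contains $\xi$. ∎

### The affine case

Write $P_0=t_1x-t_2y+\text{const}$. The pair $(\varphi_u',\psi_v')$ takes only polynomially many values on $\mathcal W_n$. Passing to a subset, we may assume it is constant on $R_n$.

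For distinct $(u,v),(\tilde u,\tilde v)\in R_n$, subtracting the two values of $E_w(x_n)$ shows that

$$t_1(\varphi_u(0)-\varphi_{\tilde u}(0))-t_2(\psi_v(0)-\psi_{\tilde v}(0))$$

is negligible. These are nonzero linear forms in $(t_1,t_2)$. By Lemma 6.1, $t_1/t_2\in\mathbb K$, and for large $n$ the number $e=t_1\varphi_u(0)-t_2\psi_v(0)$ is constant on $R_n$.

Thus the stationary sequence of slopes $\kappa_n'$ is countably valued. By Poincaré recurrence, almost surely $\kappa_n'=\kappa_0'=t_1/t_2$ for infinitely many $n$. For these $n$,

$$E_w'=\lambda^nt_1(\varphi_u'-\psi_v')$$

is negligible. Liouville's inequality gives $\varphi_u'=\psi_v'=:s$ when $n$ is large. Put

$$M(x)=\frac1{t_2}\Big(t_1x-\frac e{1-s}\Big).$$

Then $M\varphi_u=\psi_vM$ for all $(u,v)\in R_n$. By (6.1), $\rho\ge\gamma-\varepsilon_0$.

### The discrete case

Let $\Gamma$ be the group generated by $\Psi$. The limit geometries are Möbius maps, and $\kappa_n=\psi_{v_n}^{-1}\kappa_0\varphi_{u_n}$.

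For $w=(u,v)\in R_n$, the $2$-jets of $f_w$ and $g_w\circ\kappa_n$ at $x_n$ differ negligibly. After subtracting a common constant from $f_w$ and $g_w$, all these maps lie in a fixed compact subset of $\mathrm{PGL}_2(\mathbb R)$. A Möbius map depends smoothly on its $2$-jet. So $g_w^{-1}f_w=\psi_v^{-1}\kappa_0\varphi_u$ is at negligible distance from $\kappa_n$.

Put $B_w=\psi_{v_n}\psi_v^{-1}$ and $A_w=\pm\varphi_{u_n}\varphi_u^{-1}$. With the appropriate sign, the matrix $B_w\kappa_0-\kappa_0A_w$ is negligible. Let

$$Z_n=\{M\in\mathrm{Mat}_2(\mathbb R):\ B_wM=MA_w\text{ for all }w\in R_n\}.$$

By Lemma 6.1, $Z_n$ contains an invertible matrix $M_0$ for large $n$.

Suppose $\dim Z_n\ge2$. Then some nonscalar matrix $MM_0^{-1}$ commutes with every $B_w$, so the $B_w$ commute with each other. An abelian subgroup of $\Gamma$ has a cyclic subgroup of index at most two.

The finitely generated discrete group $\Gamma$ is virtually free or virtually a surface group, so it is word-hyperbolic. Its finite subgroups therefore have bounded order, and its elements of infinite order have stable word length bounded away from zero [BH, III.Γ.3]. Consequently an abelian subgroup contains only $O(n)$ elements of word length $O(n)$, uniformly over all such subgroups. But there are exponentially many distinct $B_w$. Hence $\dim Z_n\le1$ for large $n$.

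By Lemma 6.1, $\kappa_0$ belongs almost surely to the countable set $\mathrm{PGL}_2(\mathbb K)$. Let $M$ be an atom of its law, and let $\varepsilon>0$. By (2.4), there are $n_0$ and a set $\Omega'\subset\{\kappa_0=M\}$ of positive measure on which

$$\mathbb P(a_{[0,n)}\mid\mathcal G_0)\le\lambda^{-(\gamma-\varepsilon)n}\qquad(n\ge n_0).$$

By ergodicity, $\mathbb P(\Omega'\cap\{\kappa_n=M\})\ge c>0$ for infinitely many $n$. For these $n$, (2.2) gives at least $c\lambda^{(\gamma-\varepsilon_0-\varepsilon)n}$ pairs $(u,v)\in\mathcal W_n$ with $\psi_v^{-1}M\varphi_u=M$. They form a common subsystem. By (6.1), $\rho\ge\gamma-\varepsilon_0-\varepsilon$. ∎

## 7. Proof of Theorem D

This section is independent of the others. Let $(\varphi_i)$ and $(\psi_j)$ generate $A$ and $B$, and write $s_v=\psi_v'$.

**Proposition 7.1.** *Suppose $A$ is generated by two distinct maps $\varphi_0,\varphi_1$ with the same ratio $r\in(0,\frac12)$. If $A$ embeds affinely in the strongly separated set $B$, then $r^k=|s_v|$ for some $k\ge1$ and some word $v$.*

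This implies Theorem D, as follows. Given $i$, choose $j$ such that $\varphi_i$ and $\varphi_j$ have different fixed points. For each $l\ge1$, apply the proposition to a common high even power of $\varphi_i^l\varphi_j$ and $\varphi_j\varphi_i^l$. It shows that $\log|r_i|+\frac1l\log|r_j|$ lies in the rational cone generated by the logarithms of the absolute ratios of $B$. In the finite-dimensional rational vector space spanned by all these logarithms, the cone is defined by finitely many weak linear inequalities. Letting $l\to\infty$ shows that it contains $\log|r_i|$.

*Proof of Proposition 7.1.* Suppose that $r^k\ne|s_v|$ for all $k\geq1$ and all $v$. Implied constants depend only on the two systems.

Let $d>0$ be the least distance between distinct pieces $\psi_j(B)$. Strong separation gives two facts.

**(i)** A point of $B$ at distance less than $d|s_v|$ from $\psi_v(B)$ belongs to $\psi_v(B)$.

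**(ii)** A finite sequence in $B$ with consecutive distances at most $\theta$ has diameter $O(\theta)$.

For (ii), we may assume $\theta<d$. Apply (i) to the smallest cylinder containing the first point with $d|s_v|>\theta$.

*Step 1: renormalization.* We renormalize embeddings, as in [FHR, AHW]. Call an affine embedding $g:A\to B$ *reduced* if its image is not contained in one piece $\psi_j(B)$. Reduced embeddings exist, and they satisfy $|g'|\asymp1$ and $g(0)=O(1)$.

Given a reduced $g$ and a binary word $u$, let $v$ be the longest word with $g\varphi_u(A)\subset\psi_v(B)$. Then

$$g_u=\psi_v^{-1}g\varphi_u$$

is reduced. We have $|s_v|\asymp r^{|u|}$ and $(g_u)_{\tilde u}=g_{u\tilde u}$, and the associated words $v$ concatenate.

For nonempty $u$, the ratio $g_u'/g'=r^{|u|}/s_v$ differs from $1$. It takes finitely many values for words of bounded length. So, for any $l$, visits of the slope to a sufficiently short interval are more than $l$ steps apart. Consequently:

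**(iii)** For a finite set $\mathcal T\subset\mathbb R$, the upper density of times at which the slope lies within $\delta$ of $\mathcal T$ tends to zero with $\delta$, uniformly over all infinite binary words.

*Step 2: switches.* The *depth* of $\theta\ne0$ is the integer $k$ with $r^{k+1}<|\theta|\le r^k$. A *switch* of $u\in\{0,1\}^n$ at $g$ is a word $\tilde u\in\{0,1\}^n$ such that $g_{\tilde u}=g_u+\theta$ for a constant $\theta\ne0$. Its depth is that of $\theta$.

Suppose distinct words $u,\tilde u$ of length $n$ give the same slope. Then $s_v=s_{\tilde v}$ and

$$g_{\tilde u}-g_u=\frac{g'\,(\varphi_{\tilde u}(0)-\varphi_u(0))-(\psi_{\tilde v}(0)-\psi_v(0))}{s_v}.\tag{7.1}$$

The coefficient of $g'$ is nonzero. So there is a finite set $\mathcal T_n$ with the following property. If $\operatorname{dist}(g',\mathcal T_n)\ge\delta$, then all these differences are nonzero and have depth at most some $K=K(n,\delta)$. Call such a $g$ *good*.

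We claim that there is $c>0$, depending only on $r$, such that for all large $n$ and all good $g$:

**(iv)** At least half of the words $u\in\{0,1\}^n$ have switches of at least $cn$ distinct depths in $[cn,K]$.

To prove this, let $Y\subset\mathbb R$ be a finite set in which the distances from each point to the others have at most $l$ distinct depths. Then $\#Y\le C^l$, where $C=\lceil4/r\rceil$. Indeed, every point has another at distance at least $\frac12\operatorname{diam}Y$. Splitting $Y$ into $C$ parts of diameter at most $\frac r4\operatorname{diam}Y$ thus removes at least one depth for every point. The bound follows by induction on $l$.

There are only $n^{O(1)}$ slopes $g_u'$. Apply the bound to the distinct numbers $g_u(0)$ within each slope class. At most $n^{O(1)}C^{3cn}$ words have $3cn$ or fewer switch depths, and this is less than $2^{n-1}$ if $c$ is small and $n$ is large. Depths are bounded below, so only $cn+O(1)$ of them are less than $cn$. This proves (iv).

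*Step 3: many switches acting at one scale.* Choose a large integer $M$, then $K_0$ large in terms of $M$, and then $m\ge8M/c$. Put $n_0=0$.

Successively choose large $n_1,\dots,n_m$, numbers $\delta_i>0$, and $K_i=K(n_i,\delta_i)$, with

$$cn_i>K_{i-1}+n_{i-1}.$$

For each $i$, divide an infinite binary word into consecutive blocks of length $n_i$. Start from a fixed reduced embedding $g$. By (iii), we can choose $\delta_i$ so that, for every word, at least three quarters of these blocks asymptotically begin at a good embedding.

Say that a block of length $n_i$ ending at time $e$ *aims at* time $e+k$ if it has a switch of depth $k\in[cn_i,K_i]$.

Choose the binary word uniformly at random. For large $N$, at least $N/(2n_i)$ blocks of length $n_i$ begin at a good embedding and end before $N-K_i$. The letters of a block are independent of its starting embedding. So, by (iv), the expected number of pairs consisting of such a block and a time at most $N$ at which it aims is at least $cN/4$.

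Sum over $i$. For some word, some time $N_*$ is aimed at by at least $cm/4\ge2M$ blocks. Those of length $n_i$ lie in

$$[N_*-K_i-n_i,\ N_*-cn_i].$$

These ranges are disjoint. Hence the blocks are pairwise disjoint, and all end before $N_*-K_0$.

*Step 4: contradiction.* Let $U$ be the prefix of length $N_*-K_0$, and write $g_U=\psi_V^{-1}g\varphi_U$. For each of our blocks, choose a switch aiming at $N_*$. It replaces a block $(u,v)$ of $(U,V)$ by $(\tilde u,\tilde v)$.

Switches preserve slopes, and (7.1) depends on $g$ only through its slope. Their effects therefore add. Performing any set $S$ of switches gives words $U_S,V_S$ with

$$\psi_{V_S}^{-1}g\varphi_{U_S}=g_U+\sum_{b\in S}\theta_b.$$

A switch of depth $k$ is followed by $k-K_0$ further letters of $U$. So $|\theta_b|\asymp r^k/r^{k-K_0}=r^{K_0}$. Keep $M$ switches for which the $\theta_b$ have the same sign.

Fix $x\in A$ and put $y_S=g_U(x)+\sum_{b\in S}\theta_b$. The point $\psi_{V_S}(y_S)=g\varphi_{U_S}(x)$ belongs to $B$. Its distance from $\psi_{V_S}(B)$ is $O(Mr^{K_0}|s_{V_S}|)$, because $g_U(x)\in B$. By (i) and the choice of $K_0$, it follows that $y_S\in B$.

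Adding the switches one at a time now gives a sequence in $B$ with steps $O(r^{K_0})$ and diameter $\gtrsim Mr^{K_0}$. For large $M$, this contradicts (ii). ∎
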